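\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Fut}{\mathrm{Fut}}
\newcommand{\dv}{\mathrm{div}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\dx}{\,\mathrm{d}x}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\ddb}{i\partial\bar\partial}

\begin{document}
\title[A Keller--Segel--Monge--Amp\`ere system on Fano manifolds]{Global existence, convergence, and collapse for a Keller--Segel--Monge--Amp\`ere system on Fano manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Keller--Segel system - complex Monge--Amp\`ere equation - critical mass - K-stability - blowup}
\subjclass{35B40 - 35B44 - 32W20 - 32Q20}

\begin{abstract}
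The Wasserstein gradient flow of the K-energy of a Fano manifold is a Keller--Segel system at critical mass, with the complex Monge--Amp\`ere equation in place of the Poisson equation. Its dynamics is shown to be governed by K-stability. All smooth solutions are global on a K-semistable manifold, and their whole mass collapses onto subvarieties in infinite time if the manifold is not K-polystable. Assume further that the background metric is invariant under a maximal compact group of automorphisms. Then, on a K-polystable manifold, each solution converges exponentially to the unique K\"ahler--Einstein metric with the same barycentre, while each solution blows up in finite time if the Futaki invariant is not zero.
\end{abstract}

\maketitle

\section{Introduction}\label{s1}

Berman \& \"Onnheim \cite{BO} have proposed to obtain K\"ahler--Einstein metrics from the large time behaviour of a cloud of diffusing particles which attract each other. The density of the cloud obeys a drift-diffusion equation, and the attracting potential is recovered from the density through a Monge--Amp\`ere equation.

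To write down the system, let $X$ be a Fano manifold of complex dimension $n$ and real dimension $d:=2n$, and fix a K\"ahler metric $g$ on $X$. We denote its Ricci form by $\Ric$ and its volume measure, normalized to have mass one, by $\dd x$. The operators $\nabla$, $\dv$, and $\Delta$ are those of the Riemannian metric $g$. Setting $\omega_\psi:=\Ric+\ddb\psi$ and $V:=\int_X\Ric^n$, the system reads
\begin{subequations}\label{ks}
\begin{align}
&\partial_t u=\dv(\nabla u+u\nabla\psi) \quad\text{ in }(0,\infty)\times X\ ,\label{ks1}\\
&\omega_\psi^n=Vu\dx\ ,\qquad \omega_\psi>0\ ,\qquad \int_X\psi\dx=0\ ,\label{ks2}
\end{align}
\end{subequations}
with an initial condition $u(0)=u^{in}$ in the set $\mathcal P$ of smooth positive probability densities. By Yau's theorem \cite{Yau}, \eqref{ks2} has a unique solution $\psi=\psi[u]$ for each $u\in\mathcal P$, and $u\mapsto\omega_{\psi[u]}$ identifies $\mathcal P$ with the set of K\"ahler metrics in $2\pi c_1(X)$. Since
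\begin{equation}\label{ric}
\Ric(\omega_\psi)=\omega_\psi-\ddb(\ln u+\psi)\ ,
\end{equation}
the stationary solutions to \eqref{ks} are the K\"ahler--Einstein metrics. They exist if and only if $X$ is K-polystable \cite{Be16,CDS,Ti15}.

When $X$ is the round unit sphere, $\rho:=2u$ and $w:=-\psi$ solve
\[
\partial_t\rho=\dv(\nabla\rho-\rho\nabla w)\ ,\qquad -\Delta w=\rho-2\ .
\]
This is the J\"ager--Luckhaus form \cite{JL} of the Keller--Segel system, and the mass of $\rho$ has the critical value $8\pi$. In the plane, solutions with this mass are global \cite{NO}, and they may either converge to a steady state \cite{BCC} or collapse in infinite time \cite{BCM}.

Much less is known for $n\ge2$, which we assume from now on. The analysis in \cite{BO} concerns the real analogue of \eqref{ks} in $\mathbb R^n$, which is attached to a toric variety and uses the flat metric in logarithmic coordinates. There the drift is bounded and the interaction energy is convex, so that global weak solutions are supplied by the theory of Wasserstein gradient flows. These two properties are not available for \eqref{ks}. The complex setting is left open in \cite{BO}, together with the questions of regularity and large time behaviour, and we are not aware of an earlier result on global existence or blowup for \eqref{ks} with $n\ge2$.

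The purpose of this paper is to show that convergence, infinite time collapse, and finite time blowup all occur for \eqref{ks}, and that they are selected by the algebraic stability of $X$. In this respect \eqref{ks} differs from the K\"ahler--Ricci flow \cite{Cao} and the inverse Monge--Amp\`ere flow \cite{CHT}, which are global on every Fano manifold.

Our main tool is a Liapunov functional. Let $\psi_0:=\psi[1]$ and $\omega_0:=\omega_{\psi_0}$. For $u\in\mathcal P$, $\psi=\psi[u]$, and $\varphi:=\psi-\psi_0$, we set
\begin{align*}
\mathcal H(u)&:=\int_Xu\ln u\dx\ ,\qquad J(\psi):=-\frac{1}{(n+1)V}\sum_{j=0}^n\int_X\varphi\,\omega_\psi^j\wedge\omega_0^{n-j}\ ,\\
\mathcal F(u)&:=\mathcal H(u)+\int_Xu\psi\dx+J(\psi)\ .
\end{align*}
Here $J$ is Aubin's energy and $\mathcal F$ is Mabuchi's K-energy up to a constant, see \cite{Be13}. We endow $\mathcal P$ with the $C^\infty$-topology. A subset of $\mathcal P$ is thus relatively compact when it is bounded in every $C^k(X)$ and bounded away from zero.

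We begin with global existence.

\begin{theorem}\label{thm1}
For $u^{in}\in\mathcal P$, the system \eqref{ks} has a unique smooth positive solution $u$, defined on a maximal interval $[0,T_m)$.
\begin{itemize}
\item[(a)] If $\mathcal H(u)$ is bounded on $[0,T_m)$, then $T_m=\infty$ and $\{u(t):t\ge0\}$ is relatively compact in $\mathcal P$.
\item[(b)] If $X$ is K-semistable, then $T_m=\infty$.
\end{itemize}
\end{theorem}

For the planar Keller--Segel system, an entropy bound yields $L^p$-bounds by a direct energy estimate \cite{GaZa,NSY}. That estimate uses the linear relation between $\Delta\psi$ and $u$, which is lost here. Instead, we show that an entropy bound makes $\nabla\psi$ small in a scale-invariant Morrey space, up to a bounded term. This gives H\"older continuity, which we then improve by going back and forth between the two equations.

Part~(b) does not require $\mathcal F$ to be coercive. It combines a lower bound on Ding's functional with a pointwise lower bound on $u$. The role of the mass which remains outside a collapsing core is familiar from the planar problem at critical mass, see \cite{NO,Hos}.

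To describe the large time behaviour, let $G$ be the identity component of the automorphism group of $X$, and let $K\subset G$ be the identity component of the isometry group of $g$. We call $g$ \emph{symmetric} if $K$ is a maximal compact subgroup of $G$. Every K\"ahler class contains symmetric metrics, by averaging, and every $g$ is symmetric when $X$ has finitely many automorphisms. Let $\mathfrak h$ be the finite-dimensional space of real functions $h$ with zero mean such that $\nabla h$ is a real holomorphic vector field. The \emph{barycentre} $\mathbf m(u)\in\mathfrak h^*$ of $u\in\mathcal P$ is defined by
\[
\mathbf m(u)[h]:=\int_Xhu\dx\ ,\qquad h\in\mathfrak h\ .
\]

\begin{theorem}\label{thm2}
Assume that $X$ is K-polystable and $g$ is symmetric, and let $u^{in}\in\mathcal P$. There is exactly one stationary solution $u_*$ with $\mathbf m(u_*)=\mathbf m(u^{in})$. For each $k\ge0$ there are positive constants $C_k$ and $c_k$ such that
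\[
\|u(t)-u_*\|_{C^k}+\|\psi(t)-\psi[u_*]\|_{C^k}\le C_ke^{-c_kt}\ ,\qquad t\ge0\ .
\]
\end{theorem}

When $G$ is not trivial, the K\"ahler--Einstein metrics form a non-compact family on which $\mathcal F$ is constant, so the Liapunov functional alone does not prevent concentration. Concentration is ruled out by the conservation of the barycentre, which also identifies the limit.

The last result concerns manifolds with no K\"ahler--Einstein metric.

\begin{theorem}\label{thm3}
Assume that $X$ is not K-polystable and let $u^{in}\in\mathcal P$.
\begin{itemize}
\item[(a)] There holds $\limsup_{t\to T_m}\mathcal H(u(t))=\infty$.
\item[(b)] If $X$ is K-semistable, then $T_m=\infty$ and $\mathcal H(u(t))\to\infty$ as $t\to\infty$. Moreover, each weak cluster point of $u(t)\dx$ as $t\to\infty$ is supported in a proper analytic subset of $X$.
\item[(c)] If the Futaki invariant of $X$ is not zero and $g$ is symmetric, then $T_m\le T_*$ for some finite $T_*$ depending only on $(X,g)$.
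\end{itemize}
\end{theorem}

Thus, for symmetric $g$, solutions converge if and only if $X$ is K-polystable. Case~(b) occurs for some deformations of the Mukai--Umemura threefold \cite{Ti97,Li}. For del Pezzo surfaces and toric Fano manifolds, the Futaki invariant is the only obstruction to a K\"ahler--Einstein metric \cite{Ti90,WZ}. On these manifolds, with $g$ symmetric, either all solutions converge or all of them blow up in finite time. For a K-unstable manifold with zero Futaki invariant we only obtain~(a), and we do not decide whether $T_m$ is finite.

Part~(a) follows the usual scheme, in which a bounded solution accumulates at a steady state \cite{GaZa,HW}. Part~(c) rests on a virial identity.

\section{Global existence}\label{s2}

Let $\kappa>0$ be the maximum of the scalar curvature of $g$. Taking the trace of $\omega_\psi>0$, we see that, for $\psi=\psi[u]$,
\begin{equation}\label{nu}
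\nu:=(\Delta\psi+\kappa)\dx\ \text{ is a non-negative measure of mass }\kappa\ .
\end{equation}
Green's formula then gives
\begin{equation}\label{green}
|\nabla\psi(x)|\le C\int_X\dist(x,y)^{1-d}\,\dd\nu(y)\ ,\qquad \|\psi\|_{W^{1,s}}\le C(s)\ ,\quad 1\le s<\frac d{d-1}\ ,
\end{equation}
with constants which do not depend on $u$. We refer to \cite{GuZe,Sz} for standard facts from pluripotential theory and K\"ahler geometry.

\subsection{Local existence}

\begin{proposition}\label{loc}
For $u^{in}\in\mathcal P$, there is a unique maximal solution $u\in C^\infty([0,T_m)\times X)$ to \eqref{ks} with values in $\mathcal P$. It satisfies
\begin{equation}\label{low}
u(t,x)\ge e^{-\kappa t}\min u^{in}\ ,\qquad (t,x)\in[0,T_m)\times X\ .
\end{equation}
If its orbit is relatively compact in $\mathcal P$, then $T_m=\infty$.
\end{proposition}

\begin{proof}
Let $p>d$. The map $\psi\mapsto\omega_\psi^n/(V\dd x)$ is smooth from the zero mean functions in $W^{3,p}$ to the functions of mean one in $W^{1,p}$. Its differential at $\psi[u^{in}]$ is a positive multiple of the Laplacian of $\omega_{\psi[u^{in}]}$, hence an isomorphism between the spaces of zero mean functions. By the inverse function theorem, $u\mapsto\dv(u\nabla\psi[u])$ extends to a smooth map from a $W^{1,p}$-neighbourhood of $u^{in}$, within the functions of mean one, to $L^p$. Local existence and uniqueness follow from \cite[Theorem~3.3.3]{He}, and smoothness from elliptic and parabolic regularity.

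By \eqref{nu}, $\partial_tu\ge\Delta u+\nabla\psi\cdot\nabla u-\kappa u$, and the comparison principle gives \eqref{low}. Finally, if the orbit is relatively compact, then $\partial_tu$ is bounded in every $C^k(X)$. If $T_m$ were finite, $u(t)$ would converge in $\mathcal P$ as $t\to T_m$ and the solution could be continued.
\end{proof}

\subsection{A Liapunov functional}

We recall that $J$ is convex, that its differential at $\psi[u]$ is $\zeta\mapsto-\int_Xu\zeta\dx$, and that
\begin{equation}\label{IJ}
0\le J(\psi)\le-\int_Xu\varphi\dx\le(n+1)J(\psi)\ .
\end{equation}
Introducing
\[
Z(\psi):=\int_Xe^{-\psi}\dx\ ,\qquad \mathcal R(u):=\int_Xu\ln\big(Z(\psi)e^\psi u\big)\dx\ ,
\]
we have $\mathcal R\ge0$ by Jensen's inequality, and
\begin{equation}\label{split}
\mathcal F(u)=\big[J(\psi)-\ln Z(\psi)\big]+\mathcal R(u)\ .
\end{equation}
The term in brackets is Ding's functional.

\begin{lemma}\label{lyap}
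Along a solution to \eqref{ks},
\begin{equation}\label{diss}
\frac{\dd}{\dd t}\mathcal F(u)=-\mathcal D(u)\ ,\qquad \mathcal D(u):=\int_Xu|\nabla(\ln u+\psi)|^2\dx\ .
\end{equation}
Moreover, there is $C>0$ such that, for all $u\in\mathcal P$,
\begin{equation}\label{HJ}
J(\psi)\le C\big(1+\mathcal H(u)\big)\ ,\qquad \mathcal H(u)\le\mathcal F(u)+nJ(\psi)+C\ .
\end{equation}
\end{lemma}

\begin{proof}
The terms involving $\partial_t\psi$ cancel in the derivative of $\mathcal F$. That derivative is therefore $\int_X(\ln u+\psi)\partial_tu\dx$, and \eqref{diss} follows.

By \cite{Ti87}, there is $\alpha_0>0$ such that $\int_Xe^{-\alpha_0\varphi}\dx\le C$ for all $u\in\mathcal P$. Jensen's inequality gives $-\alpha_0\int_Xu\varphi\dx\le\mathcal H(u)+\ln C$. Both inequalities in \eqref{HJ} now follow from \eqref{IJ}.
\end{proof}

\subsection{Estimates under an energy bound}\label{s2.3}

This section is devoted to the following smoothing property.

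\begin{proposition}\label{smooth}
Let $\Lambda>0$ and $\tau\in(0,1)$. There is a compact subset $\mathcal K$ of $\mathcal P$, depending only on $(X,g)$, $\Lambda$, and $\tau$, with the following property. If $T\in(\tau,1]$ and $u$ is a smooth positive solution to \eqref{ks} on $[0,T]$ such that
\begin{equation}\label{Lam}
J(\psi(t))\le\Lambda\ ,\qquad t\in[0,T]\ ,
\end{equation}
then $u(t)\in\mathcal K$ for $t\in[\tau,T]$.
\end{proposition}

We fix a solution satisfying \eqref{Lam} and exponents
\[
1<q<s<\frac d{d-1}\ ,\qquad p:=\frac q{q-1}>d\ .
\]
Constants may depend on $(X,g)$, $\Lambda$, and the various exponents, but not on $u$ or $T$. We say that a function of time is \emph{controlled} if, for each $\tau\in(0,T)$, it is bounded on $[\tau,T]$ by such a constant, which may also depend on $\tau$.

\begin{lemma}\label{lelong}
For $\delta>0$ there is $r_0>0$ such that $\nu(B(x,r))\le\delta r^{d-2}$ for all $x\in X$, $r\le r_0$, and $\psi=\psi[u]$ with $J(\psi)\le\Lambda$.
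\end{lemma}

\begin{proof}
Otherwise, there are $\psi_j$ with $J(\psi_j)\le\Lambda$, points $x_j\to x_\infty$, and radii $r_j\to0$ such that $\nu_j(B(x_j,r_j))>\delta r_j^{d-2}$. We may assume that $\psi_j\to\psi_\infty$ in $L^1$. As $J$ is lower semicontinuous, $\psi_\infty-\psi_0$ is an $\omega_0$-plurisubharmonic function of finite energy. All its Lelong numbers therefore vanish \cite[Corollary~1.8]{GuZe07}.

In a holomorphic chart around $x_\infty$, write $\omega_{\psi_j}=\ddb\phi_j$, where $\phi_j-\psi_j$ is a fixed smooth function. Let $\Delta_e$ be the Euclidean Laplacian. Since $\phi_j$ is plurisubharmonic, $\nu_j\le C(\Delta_e\phi_j+1)\,\dd y$, and
\[
\theta_j(r):=r^{2-d}\int_{\{|y-x_j|<r\}}\Delta_e\phi_j\,\dd y
\]
is non-decreasing in $r$. Hence there is $c>0$ such that, for each small $r>0$, we have $\theta_j(r)\ge\theta_j(Cr_j)\ge c\delta$ for $j$ large. Letting $j\to\infty$ and then $r\to0$, we find that $\psi_\infty$ has a positive Lelong number at $x_\infty$, a contradiction.
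\end{proof}

We next use the Fefferman--Phong inequality in the form proved in \cite{CF}: for $1<q<s\le d$, $b\ge0$, and $z\in C_c^\infty(\mathbb R^d)$,
\begin{equation}\label{FP}
\|bz\|_q\le C\sup_{x,r}\Big\{r^{1-d/s}\|b\|_{L^s(B(x,r))}\Big\}\,\|\nabla z\|_q\ .
\end{equation}
For parabolic equations with drifts which are small in such Morrey spaces, see \cite{Ki} and the references therein.

\begin{lemma}\label{drift}
For $\eta>0$ there is $C_\eta>0$ with the following property. For each $t\in[0,T]$, there is a function $b\ge0$ on $X$ such that
\[
|\nabla\psi(t)|\le b+C_\eta\ ,\qquad \|bz\|_q\le\eta\|z\|_{W^{1,q}}\ ,\quad z\in W^{1,q}(X)\ .
\]
\end{lemma}

\begin{proof}
Let $\delta>0$, let $r_0$ be given by Lemma~\ref{lelong}, and let $r_1\in(0,r_0)$. We define $b(x)$ as the contribution of $B(x,r_1)$ to the right-hand side of the first inequality in \eqref{green}. Then $|\nabla\psi|\le b+Cr_1^{1-d}$. We claim that, for a suitable $r_1$,
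\begin{equation}\label{morrey}
\|b\|_{L^s(B(x,r))}\le C\delta r^{d/s-1}\ ,\qquad x\in X\ ,\ r>0\ .
\end{equation}

First let $r\le r_0/2$. By Minkowski's inequality, the restriction of $\nu$ to $B(x,2r)$ contributes at most
\[
C\nu(B(x,2r))\,r^{d/s+1-d}\le C\delta r^{d/s-1}
\]
to the left-hand side of \eqref{morrey}. By a dyadic decomposition and Lemma~\ref{lelong}, the rest of $\nu$ contributes at most
\[
C\sum_{k\ge0}(2^kr)^{1-d}\,\delta\,(2^kr)^{d-2}\le C\delta/r
\]
to $b$ at each point of $B(x,r)$. This proves \eqref{morrey} for $r\le r_0/2$.

Minkowski's inequality also gives $\|b\|_s\le Cr_1^{d/s+1-d}$, where the exponent is positive. Choosing $r_1$ so small that the right-hand side is below $\delta(r_0/2)^{d/s-1}$, we obtain \eqref{morrey} for $r>r_0/2$.

Now \eqref{FP}, applied with a fixed finite atlas and partition of unity, gives $\|bz\|_q\le C\delta\|z\|_{W^{1,q}}$ with $C$ independent of $\delta$. We take $\delta=\eta/C$.
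\end{proof}

\begin{lemma}\label{holder}
There holds $\int_\tau^T\|u(t)\|_p^p\,\dd t\le C(\tau)$ for $\tau\in(0,T)$, and there is $\alpha\in(0,1)$ such that $\|\psi\|_{C^\alpha}$ is controlled.
\end{lemma}

\begin{proof}
The function $U:=(1-\Delta)^{-1}u$ solves
\[
\partial_tU-\Delta U=\Phi:=(1-\Delta)^{-1}\dv(u\nabla\psi)\ .
\]
For $\zeta\in L^q$, set $\xi:=(1-\Delta)^{-1}\zeta$, so that $\|\xi\|_{W^{2,q}}\le C\|\zeta\|_q$. By Lemma~\ref{drift} and the embedding of $W^{1,q}$ in $L^{d/(d-1)}$,
\begin{align*}
\Big|\int_X\Phi\zeta\dx\Big|&\le\|u\|_p\big\|b|\nabla\xi|\big\|_q+C_\eta\|u\|_d\|\nabla\xi\|_{d/(d-1)}\\
&\le\big(C\eta\|u\|_p+C_\eta\|u\|_d\big)\|\zeta\|_q\ .
\end{align*}
As $\|u\|_1=1$, we have $\|u\|_d\le\|u\|_p^a$ with $a:=(1-1/d)/(1-1/p)<1$. Since also $\|U\|_p\le C\|u\|_d$, we arrive at
\[
\|\Phi\|_p\le C\eta\|u\|_p+C_\eta\|u\|_p^a\ ,\qquad \|U\|_p\le C\|u\|_p^a\ .
\]
Let $\chi(t):=t^{1/(1-a)}$, which satisfies $\chi+\chi'\le C\chi^a$ on $[0,1]$. The norm $N$ of $\chi u$ in $L^p((0,T)\times X)$ is finite. Maximal $L^p$-regularity for the heat equation, applied to $\chi U$, gives
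\[
N\le C\|\chi\Phi+\chi'U\|_{L^p((0,T)\times X)}\le C\eta N+C_\eta N^a\ .
\]
Taking $\eta$ small, we obtain $N\le C$, which is the first assertion.

In particular, given $\tau$, there is $t_0\in(\tau/4,\tau/2)$ such that $\|u(t_0)\|_p\le C(\tau)$. We shall use Duhamel's formula
\begin{equation}\label{duh}
u(t)=e^{(t-t_0)\Delta}u(t_0)+\int_{t_0}^te^{(t-t')\Delta}\dv(u\nabla\psi)(t')\,\dd t'\ .
\end{equation}
Define $\ell>1$ by $1/\ell=1/p+1/s$. By \eqref{green}, $\|u\nabla\psi\|_\ell\le C\|u\|_p$. As $p>2$, H\"older's inequality gives
\[
\|u(t)\|_\ell\le\|u(t_0)\|_\ell+C\int_{t_0}^t(t-t')^{-1/2}\|u(t')\|_p\,\dd t'\le C(\tau)\ .
\]
Ko{\l}odziej's theorem \cite{Ko} states that a bound on $\|u\|_\ell$ with $\ell>1$ implies a bound on $\|\psi[u]\|_{C^\alpha}$, for some $\alpha=\alpha(X,g,\ell)\in(0,1)$. This completes the proof.
\end{proof}

The next two lemmas transfer H\"older regularity from $\psi$ to $u$, and back with a gain.

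\begin{lemma}\label{psi2u}
Let $0<\gamma<\beta<1$. If $\|\psi\|_{C^\beta}$ is controlled, then so is $\|\ln u\|_{C^\gamma}$.
\end{lemma}

\begin{proof}
We work at times larger than $\tau/4$, and constants may depend on $\tau$. Test $\Delta\psi\ge-\kappa$ with $\chi^2(\psi-\min_{B(x,2r)}\psi)$, where $\chi$ is a cut-off function for $B(x,r)$ in $B(x,2r)$. This gives
\[
\int_{B(x,r)}|\nabla\psi|^2\dx\le Cr^{d-2+2\beta}\ .
\]
The Gaussian bounds on the heat kernel and its gradient, together with the Cauchy--Schwarz inequality, then imply that, for $\sigma\in(0,1]$,
\begin{equation}\label{kato}
\big\|e^{\sigma\Delta}|\nabla\psi|^2\big\|_\infty\le C\sigma^{\beta-1}\ ,\qquad \big\|e^{\sigma\Delta}\dv(u\nabla\psi)\big\|_\infty\le C\sigma^{\beta/2-1}\|u\|_\infty\ .
\end{equation}
With $t_0$ as in the previous proof, \eqref{duh} yields
\[
\|u(t)\|_\infty\le C(t-t_0)^{-d/(2p)}+C\int_{t_0}^t(t-t')^{\beta/2-1}\|u(t')\|_\infty\,\dd t'\ .
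\]
By the singular Gronwall lemma \cite[Lemma~7.1.1]{He}, $\|u\|_\infty$ is controlled. The norm of $e^{\sigma\Delta/2}$ from $L^\infty$ to $C^\gamma$ is at most $C\sigma^{-\gamma/2}$, and $\gamma<\beta$. Using \eqref{duh} and \eqref{kato} again, we conclude that $\|u\|_{C^\gamma}$ is controlled.

It remains to bound $u$ from below, for which we use Nash's argument \cite{Na}. By \eqref{nu}, $v:=-\ln u$ satisfies
\begin{equation}\label{v}
\partial_tv=\Delta v-|\nabla v|^2+\nabla v\cdot\nabla\psi-\Delta\psi\le\Delta v-\tfrac12|\nabla v|^2+\tfrac12|\nabla\psi|^2+\kappa\ .
\end{equation}
Since $u$ is bounded and has mass one, the measure of $\{v\le\ln2\}$ is bounded from below. Integrating \eqref{v} and using Poincar\'e's inequality, we find that the mean value $\bar v$ of $v$ satisfies
\[
\frac{\dd\bar v}{\dd t}\le-c(\bar v-\ln2)_+^2+C\ .
\]
Hence $\bar v$ is controlled. So is $\|v\|_1$, because $v$ is bounded from below. Finally, \eqref{v}, \eqref{kato}, and the comparison principle give, for $t\ge\tau$,
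\[
v(t)\le C(t-\tau/2)^{-d/2}\|v(\tau/2)\|_1+C\int_{\tau/2}^t\big[(t-t')^{\beta-1}+1\big]\,\dd t'\le C\ .\qedhere
\]
\end{proof}

The following lemma only needs the classical second order estimate and the familiar device of smoothing the data and interpolating. Stronger estimates, which could be used instead, are obtained in the preprints \cite{CC,LWZ}.

\begin{lemma}\label{u2psi}
Let $\gamma\in(0,1)$ be such that $\beta:=\gamma d/(d-1)\ne1$. If $u\in\mathcal P$ and $\psi=\psi[u]$ satisfy $\|\ln u\|_{C^\gamma}+\|\psi\|_{C^\gamma}\le A$, then $\|\psi\|_{C^\beta}\le C(A)$.
\end{lemma}

\begin{proof}
With $f:=\ln u-\varphi$, equation \eqref{ks2} reads $(\omega_0+\ddb\varphi)^n=e^{\varphi+f}\omega_0^n$. For $\varepsilon\in(0,1]$, choose a smooth function $f_\varepsilon$ such that
\[
\|f_\varepsilon-f\|_\infty\le C\varepsilon^\gamma\ ,\qquad \|f_\varepsilon\|_{C^2}\le C\varepsilon^{\gamma-2}\ .
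\]
By \cite{Au,Yau}, there is a K\"ahler form $\omega_\varepsilon=\omega_0+\ddb\varphi_\varepsilon$ with $\omega_\varepsilon^n=e^{\varphi_\varepsilon+f_\varepsilon}\omega_0^n$. The maximum principle gives $\|\varphi_\varepsilon-\varphi\|_\infty\le C\varepsilon^\gamma$.

Set $\Theta:=\tr_{\omega_0}\omega_\varepsilon$ and $\Theta':=\tr_{\omega_\varepsilon}\omega_0$. As $\omega_\varepsilon^n\le C\omega_0^n$, we have $\Theta\le C(\Theta')^{n-1}$. Moreover,
\[
\Ric(\omega_\varepsilon)=\Ric(\omega_0)+\omega_0-\omega_\varepsilon-\ddb f_\varepsilon\le C\varepsilon^{\gamma-2}\omega_0\ .
\]
The Aubin--Yau inequality states that
\[
\tr_{\omega_\varepsilon}\ddb\ln\Theta\ge-\frac{\tr_{\omega_0}\Ric(\omega_\varepsilon)}{\Theta}-c_0\Theta'\ ,
\]
where $c_0\ge0$ depends only on $\omega_0$. At a maximum point of $\ln\Theta-(c_0+1)\varphi_\varepsilon$, we therefore have
\[
\Theta'\le n(c_0+1)+C\varepsilon^{\gamma-2}/\Theta\ ,\qquad\text{so that}\qquad \Theta^{n/(n-1)}\le C\Theta+C\varepsilon^{\gamma-2}\ .
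\]
Since $\varphi_\varepsilon$ is bounded, it follows that $\Theta\le C\varepsilon^{-a}$ on $X$, with $a:=(2-\gamma)(n-1)/n$. By linear elliptic estimates, $\|\varphi_\varepsilon\|_{C^\lambda}\le C(\lambda)\varepsilon^{-a}$ for $\lambda\in(1,2)$.

Observe that
\[
\frac{2\gamma}{\gamma+a}=\frac{\gamma d}{d-2+\gamma}>\beta\ .
\]
We may thus choose $\lambda\in(1,2)$ with $\lambda\gamma>\beta(\gamma+a)$. By interpolation,
\[
\|\varphi_\varepsilon-\varphi_{\varepsilon/2}\|_{C^\beta}\le C\varepsilon^{\gamma-\beta(\gamma+a)/\lambda}\ ,
\]
where the exponent is positive. Summing over $\varepsilon=2^{-k}$, $k\ge0$, proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{smooth}]
Assume that $\|\psi\|_{C^\beta}$ is controlled for some $\beta\in(0,1)$, as is the case for $\beta=\alpha$ by Lemma~\ref{holder}. Applying Lemmas~\ref{psi2u} and~\ref{u2psi} with $\gamma$ close to $\beta$, we may replace $\beta$ by an exponent which exceeds $(1+1/d)\beta$ and differs from one.

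After finitely many steps we reach an exponent larger than one. Then $\|u\nabla\psi\|_{C^\gamma}$ is controlled for some $\gamma\in(0,1)$. Since
\[
\|e^{\sigma\Delta}\dv Y\|_{C^1}\le C\sigma^{\gamma/2-1}\|Y\|_{C^\gamma}
\]
for every vector field $Y$, we deduce from \eqref{duh} that $\|\ln u\|_{C^1}$ is controlled.

By the estimates of Chen \& He \cite{CH}, a bound on $\ln u$ in $W^{1,p}$ with $p>d$ implies a bound on $\psi[u]$ in $W^{3,p}$. Hence $\psi$ is controlled in a space $C^{2+\gamma}$, and \eqref{ks2} is uniformly elliptic. From then on, each use of \eqref{duh} followed by the Schauder estimates for \eqref{ks2} gains at least one derivative. All norms $\|\ln u\|_{C^k}$ are therefore controlled.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm1}~(a)]
By \eqref{HJ}, $J(\psi)$ is bounded on $[0,T_m)$. Apply Proposition~\ref{smooth} on the intervals $[t-T,t]$, with $T:=\min\{1,T_m/2\}$ and $\tau:=T/2$. It shows that the orbit is relatively compact in $\mathcal P$, and $T_m=\infty$ by Proposition~\ref{loc}.
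\end{proof}

\subsection{The K-semistable case}

By a theorem of Li \cite{Li}, $X$ is K-semistable if and only if Ding's functional $J-\ln Z$ is bounded from below. In that case $\mathcal F$ is bounded from below as well, and \eqref{split} and \eqref{diss} give
\begin{equation}\label{Rb}
\sup_{t<T_m}\mathcal R(u(t))<\infty\ ,\qquad \int_0^{T_m}\mathcal D(u(t))\,\dd t<\infty\ .
\end{equation}
On any Fano manifold, they also give
\begin{equation}\label{JZ}
J(\psi(t))\le\mathcal F(u^{in})+\ln Z(\psi(t))\ .
\end{equation}

\begin{lemma}\label{set}
For $u\in\mathcal P$ and a measurable set $A\subset X$ of positive measure,
\[
\Big(\ln Z(\psi)-\ln\int_Ae^{-\psi}\dx\Big)\int_Au\dx\le\mathcal R(u)+\ln2\ .
\]
\end{lemma}

\begin{proof}
Set $y:=\int_Au\dx$ and $y_0:=Z(\psi)^{-1}\int_Ae^{-\psi}\dx$. We may assume that $y_0<1$. Jensen's inequality on $A$ and on its complement gives
\[
\mathcal R(u)\ge y\ln\frac y{y_0}+(1-y)\ln\frac{1-y}{1-y_0}\ge-\ln2-y\ln y_0\ .\qedhere
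\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm1}~(b)]
By \eqref{green}, there is $C_1>0$ such that $A(t):=\{\psi(t)\ge-C_1\}$ has measure at least $1/2$ for all $t$. Using \eqref{low}, we obtain
\[
\int_{A(t)}e^{-\psi(t)}\dx\le e^{C_1}\ ,\qquad \int_{A(t)}u(t)\dx\ge\frac12e^{-\kappa t}\min u^{in}\ .
\]
Lemma~\ref{set} and \eqref{Rb} then give $\ln Z(\psi(t))\le C_1+Ce^{\kappa t}$, where $C$ depends on $u^{in}$. By \eqref{JZ} and \eqref{HJ},
\[
\mathcal H(u(t))\le Ce^{\kappa t}\ ,\qquad t\in[0,T_m)\ .
\]
A finite value of $T_m$ would thus contradict part~(a).
\end{proof}

\section{Bounded solutions}\label{s3}

The group $G$ acts on $\mathcal P$ by push-forward of the measure $u\dx$, and we write $\sigma\cdot u$ for this action. It corresponds to the natural action on K\"ahler metrics. Since $X$ is simply connected, $\mathfrak h$ is isomorphic to the Lie algebra of $K$: the Killing fields of $g$ are the images of the gradients $\nabla h$, $h\in\mathfrak h$, under the complex structure.

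\subsection{A conservation law}

By \eqref{ric}, the Futaki invariant of a real holomorphic vector field $\xi$ is
\begin{equation}\label{fut}
\Fut(\xi)=-\int_Xu\,\xi(\ln u+\psi[u])\dx\ .
\end{equation}
The right-hand side does not depend on $u\in\mathcal P$ \cite{Fu}. In particular, it vanishes when \eqref{ks} has a stationary solution. Multiplying \eqref{ks1} by $h$ and integrating by parts gives the following identity.

\begin{lemma}\label{virial}
For $h\in\mathfrak h$ and $t\in[0,T_m)$,
\[
\mathbf m(u(t))[h]=\mathbf m(u^{in})[h]+t\,\Fut(\nabla h)\ .
\]
\end{lemma}

For the rest of this section, $X$ is K-polystable and $g$ is symmetric. The barycentre is then conserved, and the set $\mathcal S\subset\mathcal P$ of stationary solutions is not empty. We use three known results.
\begin{itemize}
\item The set $\mathcal S$ is a single orbit of $G$ \cite{BM}.
\item The group $G$ is the complexification of $K$. For $u_*\in\mathcal S$, with metric $\omega_*$, the stabilizer of $u_*$ is conjugate to $K$, and the kernel of $\Box+1$, where $\Box:=\tr_{\omega_*}\ddb$, has dimension $\dim\mathfrak h$ \cite{Mat}.
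\item The functional $\mathcal F$ is $G$-invariant and, for some positive constants $c$ and $C$ \cite{DR},
\begin{equation}\label{DR}
\mathcal F(u)\ge c\inf_{\sigma\in G}J(\psi[\sigma\cdot u])-C\ ,\qquad u\in\mathcal P\ .
\end{equation}
\end{itemize}

\subsection{Time-independent estimates}

The barycentre of any $u\in\mathcal P$ belongs to the open convex set
\[
\mathcal O:=\big\{\mathbf m\in\mathfrak h^*:\ \mathbf m[h]<\max h\ \text{ for all }h\in\mathfrak h\setminus\{0\}\big\}\ .
\]
Lemmas~\ref{proper} and~\ref{bij} below are versions of the centre of mass argument of Bourguignon, Li \& Yau \cite{BLY}, in the general form developed by Biliotti \& Ghigi \cite{BG}.

\begin{lemma}\label{proper}
Let $\sigma_j\in G$ and $\tilde u_j\in\mathcal P$, $j\ge1$. Assume that $\mathcal H(\tilde u_j)$ is bounded and that $\mathbf m(\sigma_j\cdot\tilde u_j)$ stays in a compact subset of $\mathcal O$. Then $(\sigma_j)$ is relatively compact in $G$.
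\end{lemma}

\begin{proof}
We may assume that $\mathfrak h\ne\{0\}$. By the Cartan decomposition, $\sigma_j=\exp(s_j\nabla h_j)k_j$ with $k_j\in K$, $s_j\ge0$, and $h_j$ in the unit sphere of $\mathfrak h$. As $K$ preserves $\mathcal H$, we may assume that $k_j$ is the identity.

Suppose that $s_j\to\infty$ along a subsequence. After a further extraction, $h_j\to h\ne0$ and $\mathbf m(\sigma_j\cdot\tilde u_j)\to\mathbf m_\infty\in\mathcal O$. By the Dunford--Pettis theorem, we may also assume that $\tilde u_j$ converges weakly in $L^1$ to a probability density $\tilde u$. Fix $s>0$. A function increases along its gradient flow, so that, for $j$ large,
\[
\mathbf m(\sigma_j\cdot\tilde u_j)[h_j]\ge\int_X\big(h_j\circ\exp(s\nabla h_j)\big)\tilde u_j\dx\ .
\]
Letting $j\to\infty$ gives
\[
\mathbf m_\infty[h]\ge\int_X\big(h\circ\exp(s\nabla h)\big)\tilde u\dx\ .
\]

Being the Hamiltonian of a Killing field, $h$ is a Morse--Bott function with only one component of local maxima \cite{At}. The stable manifolds of the other critical components have positive codimension. Hence $h\circ\exp(s\nabla h)\to\max h$ almost everywhere as $s\to\infty$. We conclude that $\mathbf m_\infty[h]\ge\max h$, which contradicts $\mathbf m_\infty\in\mathcal O$.
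\end{proof}

\begin{proposition}\label{bdd}
The orbit $\{u(t):t\ge0\}$ is relatively compact in $\mathcal P$.
\end{proposition}

\begin{proof}
By \eqref{diss} and \eqref{DR}, we can write $u(t)=\sigma_t\cdot\tilde u_t$ with $J(\psi[\tilde u_t])$ bounded. Since $\mathcal F(\tilde u_t)=\mathcal F(u(t))\le\mathcal F(u^{in})$, it follows from \eqref{HJ} that $\mathcal H(\tilde u_t)$ is bounded. As $\mathbf m(u(t))=\mathbf m(u^{in})$, Lemma~\ref{proper} shows that $\{\sigma_t\}$ is relatively compact in $G$. The Jacobians of the maps $\sigma_t$ are thus bounded from above and below, so that $\mathcal H(u(t))$ is bounded. We conclude with Theorem~\ref{thm1}~(a).
\end{proof}

\subsection{Stabilization}

\begin{lemma}\label{bij}
The map $\mathbf m:\mathcal S\to\mathcal O$ is bijective. Furthermore, let $u_*\in\mathcal S$. If $(\Box+1)\zeta=0$ and $\int_Xh\zeta u_*\dx=0$ for all $h\in\mathfrak h$, then $\zeta=0$.
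\end{lemma}

\begin{proof}
The set $\mathcal S\simeq G/K$ is a connected manifold of dimension $\dim\mathfrak h$. For $h\in\mathfrak h$, the curve $s\mapsto\exp(s\nabla h)\cdot u_*$ lies in $\mathcal S$. Its derivative at $s=0$ is $-u_*\zeta_h$, where $\zeta_h:=u_*^{-1}\dv(u_*\nabla h)$, and
\begin{equation}\label{pair}
-\int_Xh\zeta_hu_*\dx=\int_Xu_*|\nabla h|^2\dx>0\ ,\qquad h\ne0\ .
\end{equation}
Hence $\mathbf m:\mathcal S\to\mathcal O$ is a local diffeomorphism. It is proper by Lemma~\ref{proper}, so it is a covering map. As $\mathcal O$ is convex, it is bijective.

Differentiating $\Ric(\omega)=\omega$ along the same curve and taking the trace gives $(\Box+1)\zeta_h=0$. By \eqref{pair}, the map $h\mapsto\zeta_h$ is injective. Comparing dimensions, we see that its range is the kernel of $\Box+1$. The last assertion now follows from \eqref{pair}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm2}]
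Lemma~\ref{bij} provides the unique $u_*\in\mathcal S$ with $\mathbf m(u_*)=\mathbf m(u^{in})$. By Proposition~\ref{bdd}, all space and time derivatives of $u$ and $\psi$ are bounded. Thus $t\mapsto\mathcal D(u(t))$ is uniformly continuous, and it tends to zero by \eqref{Rb}. Every cluster point of $u(t)$ is therefore stationary and has barycentre $\mathbf m(u^{in})$. Hence $u(t)\to u_*$ in $\mathcal P$.

To obtain the rate, set $\psi_*:=\psi[u_*]$ and $z:=u/u_*-1$. Let $\zeta$ be the function $\psi-\psi_*$ minus its mean value for the measure $u_*\dx$. By \eqref{ks2}, both $z$ and $\ln(1+z)$ are equal to $\Box\zeta+O(|\nabla^2\zeta|^2)$. Since $\ln u_*+\psi_*$ is constant, there is a function $c(t)$ such that
\[
(\Box+1)\zeta=\ln u+\psi-c(t)+O(|\nabla^2\zeta|^2)\ .
\]
The left-hand side has zero mean for $u_*\dx$. Poincar\'e's inequality thus gives, as $t\to\infty$,
\[
\|(\Box+1)\zeta\|_2\le C\mathcal D(u)^{1/2}+o(1)\|\zeta\|_{W^{2,2}}\ .
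\]
Also, $\int_Xhzu_*\dx=0$ for $h\in\mathfrak h$, so that
\[
\int_Xh(\Box\zeta)u_*\dx=o(1)\|\zeta\|_{W^{2,2}}\ .
\]
By Lemma~\ref{bij}, the elliptic operator $\Box+1$, supplemented with these finitely many linear forms, is injective on $W^{2,2}$. Together they therefore control the $W^{2,2}$-norm. Absorbing the small terms, we find, for $t$ large,
\begin{equation}\label{zD}
\|z\|_2^2\le C\|\zeta\|_{W^{2,2}}^2\le C\mathcal D(u)\ .
\end{equation}

Next, using the convexity of $J$ and again that $\ln u_*+\psi_*$ is constant,
\begin{align*}
\mathcal F(u)-\mathcal F(u_*)&=\int_Xu\ln\frac u{u_*}\dx+\int_Xu(\psi-\psi_*)\dx+J(\psi)-J(\psi_*)\\
&\le\int_Xu\ln\frac u{u_*}\dx\le\int_Xz^2u_*\dx\ .
\end{align*}
It follows from \eqref{diss} and \eqref{zD} that the non-negative quantity $\mathcal F(u(t))-\mathcal F(u_*)$ decays exponentially. The same two relations then show that the norms of $z$ and $\zeta$ in $L^2((t,t+1)\times X)$ decay exponentially. Interpolating with the uniform bounds on all derivatives completes the proof.
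\end{proof}

\section{Unbounded solutions}\label{s4}

In this section $X$ is not K-polystable, so that \eqref{ks} has no stationary solution.

\begin{proof}[Proof of Theorem~\ref{thm3}~(a)]
Suppose that $\mathcal H(u)$ is bounded. By Theorem~\ref{thm1}~(a), the solution is global and its orbit is relatively compact. In particular $\mathcal F(u)$ is bounded, and \eqref{diss} provides a sequence of times along which $\mathcal D(u)\to0$. Any cluster point along this sequence is a stationary solution, a contradiction.
\end{proof}

For part~(b), we first show that the whole mass concentrates whenever the energy is large.

\begin{lemma}\label{conc}
Assume that $X$ is K-semistable and that $J(\psi(t_j))\to\infty$ for a sequence $(t_j)$. Then each weak cluster point of $(u(t_j)\dx)$ is supported in a proper analytic subset of $X$.
\end{lemma}

\begin{proof}
Passing to a subsequence, we may assume that $u(t_j)\dx$ converges to the given cluster point and that $\psi(t_j)\to\psi_\infty$ in $L^1$. Let $Y$ be the set of points $x$ for which there is no $c>1$ such that $e^{-c\psi_\infty}$ is integrable near $x$.

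By the semicontinuity theorems of Demailly \& Koll\'ar \cite{DK}, $Y$ is a proper analytic subset of $X$, and $\int_Ae^{-\psi(t_j)}\dx$ is bounded for each compact set $A\subset X\setminus Y$. On the other hand, $Z(\psi(t_j))\to\infty$ by \eqref{JZ}. Lemma~\ref{set} and \eqref{Rb} now imply that $\int_Au(t_j)\dx\to0$ for each such $A$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm3}~(b)]
The solution is global by Theorem~\ref{thm1}~(b). In view of \eqref{HJ} and Lemma~\ref{conc}, it suffices to show that $J(\psi(t))\to\infty$.

Suppose that $J(\psi(t_j))$ is bounded for a sequence $t_j\to\infty$. By \eqref{HJ}, we may assume that $u(t_j)$ converges weakly in $L^1$ to a probability density $u_\infty$. Let $t_j'\in[t_j,t_j+1]$ be a time at which $J(\psi)$ attains its maximum over this interval. For $\xi\in C^1(X)$, \eqref{ks1} and \eqref{Rb} give
\[
\Big|\int_X\xi\big(u(t_j')-u(t_j)\big)\dx\Big|\le\|\nabla\xi\|_\infty\Big(\int_{t_j}^{t_j+1}\mathcal D(u)\,\dd t\Big)^{1/2}\longrightarrow0\ .
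\]
Thus $u(t_j')\dx$ converges to $u_\infty\dx$, which gives no mass to proper analytic subsets. By Lemma~\ref{conc}, $J(\psi(t_j'))$ is bounded.

Proposition~\ref{smooth} then shows that $u(t)$ lies in a fixed compact subset of $\mathcal P$ for $t\in[t_j+1/2,t_j+1]$. By \eqref{Rb}, these intervals contain times along which $\mathcal D(u)\to0$. This again produces a stationary solution, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm3}~(c)]
The group $G$ is linear algebraic, and it is the semidirect product of the complexification of $K$ and of its unipotent radical. The Futaki invariant vanishes on the Lie algebra of the unipotent radical \cite{Mab}. It also vanishes on that of $K$, as we see by taking $u=1$ in \eqref{fut}, the function $\psi_0$ being $K$-invariant.

Since it is not identically zero, there is $h\in\mathfrak h$ such that $\Fut(\nabla h)>0$. As $\mathbf m(u(t))[h]$ lies between $\min h$ and $\max h$, Lemma~\ref{virial} gives
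\[
T_m\le T_*:=\frac{\max h-\min h}{\Fut(\nabla h)}\ .\qedhere
\]
\end{proof}

\section{Related models}\label{s5}

We close by showing that the mass in \eqref{ks} is critical. Changing the mass amounts to replacing \eqref{ks1} by
\[
\partial_tu=\dv(\nabla u+Mu\nabla\psi)\ ,\qquad M>0\ ,
\]
while keeping \eqref{ks2}. Assume that $g$ is K\"ahler--Einstein with Einstein constant one and that $\mathfrak h\ne\{0\}$, as is the case for projective space. Then $\Delta h=-2h$ for $h\in\mathfrak h$ \cite{Mat}. The vanishing of \eqref{fut} reads $\int_Xu\nabla h\cdot\nabla\psi\dx=\int_Xu\Delta h\dx$, and therefore
\[
\frac{\dd}{\dd t}\mathbf m(u)=2(M-1)\,\mathbf m(u)\ .
\]
Since $\mathbf m$ is bounded on $\mathcal P$, no smooth solution with $\mathbf m(u^{in})\ne0$ is global when $M>1$. On such manifolds, Theorems~\ref{thm1}~(b) and~\ref{thm2} thus fail for every larger mass.

Two questions on \eqref{ks} itself are not answered here. The first is whether finite time blowup occurs on every K-unstable manifold, which would be the converse of Theorem~\ref{thm1}~(b). The second is whether the convergence in Theorem~\ref{thm2} persists for a metric $g$ which is not symmetric, when $G$ is not trivial.

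\end{document}
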